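\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amsmath,amsfonts,natbib}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Wi}{\mathrm{Wishart}}

\begin{document}

\title{Minimax detection and estimation in high-dimensional canonical correlation models with unknown covariances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Canonical correlation analysis, multivariate analysis of variance and signal detection in colored noise all rely on the eigenvalues of a ratio of two covariance estimates. In high dimensions these eigenvalues reveal a low-rank signal only above a threshold. This threshold is known to limit fully invariant procedures, but the Hunt--Stein theorem fails for the general linear group, and so it has not been known whether other procedures can do better. In this article we show that they cannot. For signals of any fixed rank, the eigenvalue threshold is the minimax detection threshold, and below it the best eigenvalue test is asymptotically minimax among all tests. For rank one, the sample canonical variable and weight vector attain the exact asymptotic minimax accuracy. The lower bounds come from a prior on a lower triangular factor that turns a mirror-Wishart matrix into a Wishart matrix. In contrast, the sample canonical loading vector is not minimax, and we improve on it with an estimator that is equivariant under the lower triangular group.
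\end{abstract}

\section{Introduction}
Low-dimensional relationships between large sets of variables are sought in genomics \citep{witten}, econometrics \citep{bg} and array signal processing \citep{ns}. In a typical study, $p$ variables of one kind and $q$ of another are measured on each of $n$ units. One asks whether a linear combination of the first set is correlated with a linear combination of the second, and if so, which one. The standard tool is canonical correlation analysis \citep{hotelling}. Two other classical problems lead to the same eigenvalue calculation: multivariate analysis of variance (MANOVA), and detection of a signal in noise whose covariance is estimated from a noise-only sample.

When $p/n\to a$ and $q/n\to b$, these methods undergo a phase transition of the kind found by \citet{bbp}. A population correlation $\rho$ produces an outlying sample eigenvalue only if $\rho>\rho_c$, where
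\begin{equation}\label{eq:rhoc}
\rho_c^4=\frac{ab}{(1-a)(1-b)}
\end{equation}
\citep{ns,djo,bhpz}. Below this threshold, \citet{jo} obtained the limiting power of the best eigenvalue test against a signal of rank one. Above it, \citet{bg} obtained the limiting angle between the sample and population canonical variables.

These results concern procedures that are invariant under all nonsingular linear transformations of the variables. They leave open whether (\ref{eq:rhoc}) is a limit of the problem or only of the method. For principal components in white noise the relevant group is compact, and the eigenvalue threshold is known to apply to all tests \citep{omh,pwbm}. The general linear group is not amenable, however, and invariance under it can be costly \citep{eg}. \citet{js} showed that the best fully equivariant covariance estimator is dominated by one that is equivariant only under the lower triangular group, and \citet{lindon} found a similar loss for invariant e-variables. Exact minimaxity of invariant tests has been established in special cases with $q=1$ \citep{gks,gk,shal}. Minimax theory for canonical correlation analysis gives rates up to constants \citep{gao,mali}, which does not locate a threshold. The usual device of fixing the covariance at the identity does not help either, because the threshold for a known covariance is smaller. To our knowledge the question has remained open.

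This article answers it. Our approach is related to the treatment of the array normal model by \citet{gh}. They work with a product of lower triangular groups, and compute a minimax estimator using the mirror-Wishart distribution: If $L$ is the Cholesky factor of a standard Wishart matrix, then $LL^T$ is orthogonally invariant but $L^TL$ is not. This asymmetry appears twice below. In Section \ref{sec:prior} we choose a prior on a triangular nuisance factor that cancels it. In Section \ref{sec:approx} we show that under this prior the data matrices carry asymptotically no useful information beyond their row spaces. Sections \ref{sec:test} and \ref{sec:est} deduce the minimax detection threshold, power and estimation accuracy. In Section \ref{sec:load} we instead exploit the asymmetry, and obtain a triangular equivariant estimator that beats the sample loading vector. A discussion is given in Section \ref{sec:disc}, and all proofs are in the appendix.

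\section{A least favorable prior for spiked models}\label{sec:prior}
\subsection{The spiked models}
We consider three models for a $p\times n$ normal data matrix $X$ with independent columns. Each has a $q$-dimensional subspace $W\subset\mathbb R^n$ and signal strengths $1>\rho_1\ge\cdots\ge\rho_r>0$.
\begin{description}
\item[Signal detection (SD).] The columns have mean zero. The first $q$ have covariance $\Sigma+\Psi\Psi^T$, where $\Psi$ is $p\times r$, and the others have covariance $\Sigma$. With $\theta_j$ the eigenvalues of $\Psi^T\Sigma^{-1}\Psi$, we set $\rho_j^2=q\theta_j/(n+q\theta_j)$.
\item[MANOVA (MV).] The columns have covariance $\Sigma$ and $\E X=(B,0)$, where $B$ is $p\times q$ of rank $r$. With $\delta_j$ the nonzero eigenvalues of $B^T\Sigma^{-1}B$, we set $\rho_j^2=\delta_j/(n+\delta_j)$.
\item[Canonical correlation (CC).] We also observe a $q\times n$ matrix $Y$. The pairs of columns of $X$ and $Y$ are i.i.d.\ mean-zero normal, the columns of $X$ have covariance $\Sigma$, and the nonzero canonical correlations are $\rho_1,\ldots,\rho_r$.
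\end{description}
In SD and MV, $W$ is spanned by the first $q$ coordinate vectors. In CC it is the row space of $Y$. Let $\Theta_n(\rho)$ be the set of all parameters with strengths $\rho=(\rho_1,\ldots,\rho_r)$, and let $\Theta_n(0)$ be the null hypothesis of no signal. The positive definite nuisance covariances are unrestricted. In all results about these models, $r$ and $\rho$ are fixed, $p/n\to a\in(0,1)$ and $q/n\to b\in(0,1)$.

Each model can be written as
\begin{equation}\label{eq:form}
X=A\begin{pmatrix}U^0\\ Z\end{pmatrix},\qquad AA^T=\Sigma,
\end{equation}
where $A$ is an arbitrary nonsingular matrix, $U^0$ is $r\times n$, and $Z$ is standard normal and independent of $U^0$. In SD, the $j$th row of $U^0$ has variance $1+\theta_j$ in its first $q$ entries and variance one elsewhere. In MV it is a standard normal vector plus $\sqrt{\delta_j}f_j$, where the $f_j$ are unknown orthonormal vectors in $W$. In CC, $Y$ has a representation of the same form, and the $j$th signal rows of $X$ and $Y$ are standard normal vectors with entrywise correlation $\rho_j$. The $j$th row of $U^0$ has expected squared length $n\kappa_j$, where $\kappa_j=1/(1-\rho_j^2)$ in SD and MV and $\kappa_j=1$ in CC. Under the null hypothesis (\ref{eq:form}) holds with $\rho=0$.

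Let $V$ be the row space of $X$ and let $P_W$ be the projection onto $W$. The compression of $P_W$ to $V$ has eigenvalues $\lambda_1\ge\cdots\ge\lambda_p$, with unit eigenvectors $v_1,\ldots,v_p\in V$. The $\lambda_j$ are the roots of $|XP_WX^T-\lambda XX^T|=0$. In CC they are the squared sample canonical correlations. Their distribution depends on the parameter only through $\rho$.

\subsection{Model invariance and the mirror-Wishart distribution}
It is no harder to treat a more general model with $K$ data matrices,
\begin{equation}\label{eq:gen}
X_k=A_k\begin{pmatrix}U_k\\ Z_k\end{pmatrix}\in\mathbb R^{p_k\times n},\qquad 2r\le p_k\le n-r,\qquad k=1,\ldots,K.
\end{equation}
Here the $U_k$ are $r\times n$ matrices of rank $r$ with an arbitrary joint distribution, which need not be normal. The $Z_k$ are standard normal, independent of each other and of $U=(U_1,\ldots,U_K)$. The model is invariant under a product of general linear groups, and the row spaces $\mathbf V=(V_1,\ldots,V_K)$ form a maximal invariant. We write $\Phi_k=U_kU_k^T$ and $\bar U_k=\Phi_k^{-1/2}U_k$, and drop the subscript $k$ when discussing one matrix.

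To see what $X$ reveals beyond $V$, suppose that $r=1$, that $A$ is orthogonal and that $U$ is standard normal. Gram--Schmidt orthogonalization of the rows, starting with $U$, gives $X=ALQ$, where $L$ is lower triangular and $LL^T\sim\Wi_p(n,I)$. Then $X^TX=Q^T(L^TL)Q$. The matrix $L^TL$ has the mirror-Wishart distribution of \citet{gh}, and by their Lemma 1,
\begin{equation}\label{eq:mirror}
\E[L^TL]=\diag(n+p+1-2j:\ j=1,\ldots,p).
\end{equation}
The first entry is $n+p-1$, while the others average $n-1$. Thus $X^TX$ is inflated in the direction of the signal row, and a non-invariant procedure can use this. However, the leading diagonal block of $L$ can be altered by a triangular nuisance parameter. We choose it so that the inflation disappears.

\begin{definition}\label{def:prior}
Under the prior $\Pi$, independently for each $k$ and independently of $U$ and the $Z_k$,
\[
A_k=\Gamma_k\begin{pmatrix}M_k&0\\0&I_{p_k-r}\end{pmatrix},
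\]
where $\Gamma_k$ is uniform on the orthogonal group, and $M_k$ is an independent lower triangular matrix with $M_k^TM_k\sim\Wi_r(n-p_k,I)$.
\end{definition}

Priors that perturb the identity in a few directions so as to make an invariant test Bayes go back to \citet{ks}, who used them to prove admissibility. Under their priors the signal strength is random. Under $\Pi$ the distribution of $U$, and hence the signal strength, is left as it is.

For a $p$-dimensional subspace $V$, let $\nu_V$ be the distribution of $\Gamma J^{1/2}Q$. Here the rows of $Q$ are an orthonormal basis of $V$, $J\sim\Wi_p(n-r,I)$, and $\Gamma$ is an independent uniform orthogonal matrix. This distribution does not depend on the choice of $Q$.

\begin{lemma}\label{lem:density}
Under $\Pi$, the $X_k$ are conditionally independent given $(U,\mathbf V)$, and each has the conditional density
\[
h(X,U)=|\Phi|^{-(n-p)/2}\exp\{\tr[(I-\Phi^{-1})\Xi]/2\},\qquad \Xi=\big(\bar U(X^TX)^{+}\bar U^T\big)^{-1},
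\]
with respect to $\nu_V$. Under $\nu_V$, $\Xi\sim\Wi_r(n-p,I)$.
\end{lemma}
Here $(X^TX)^+$ is the Moore--Penrose inverse. Note that $h\equiv1$ if the signal rows are orthonormal.

\section{Approximation by the row spaces}\label{sec:approx}
Let $P_n$ be the joint distribution of $(U,\mathbf V,X_1,\ldots,X_K)$ under $\Pi$. Let $\tilde P_n$ give $(U,\mathbf V)$ the same distribution, but draw the $X_k$ independently from $\nu_{V_k}$. Under $\tilde P_n$ the data are obtained from the row spaces by a randomization that involves neither $U$ nor its distribution. Any procedure is then a randomized fully invariant procedure.

\begin{theorem}\label{thm:general}
Let $K$ and $r$ be fixed.
\begin{enumerate}
\item[(i)] If $\Phi_k=I$ almost surely for each $k$, then $P_n=\tilde P_n$.
\item[(ii)] If $n-p_k\to\infty$ and $\Phi_k=I+O_P((n-p_k)^{-1/2})$ for each $k$, then $P_n$ is contiguous to $\tilde P_n$.
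\item[(iii)] Suppose in addition that $\bar U_k\bar U_k'^T\to0$ in probability for each $k$, where $U$ and $U'$ are conditionally i.i.d.\ given $\mathbf V$. Then the total variation distance between the distributions of $(X_1,\ldots,X_K)$ under $P_n$ and $\tilde P_n$ tends to zero.
\end{enumerate}
\end{theorem}

Part (i) gives a finite-sample Hunt--Stein conclusion for testing between distributions of $U$ with orthonormal rows, although the group is not amenable. Part (ii) transfers statements about convergence in probability from the row spaces to the full data. Part (iii) says that if the row spaces do not locate the signal, then the rest of the data does not help to detect it.

To apply the theorem to SD, MV and CC, we take $U=\diag(n\kappa_j)^{-1/2}U^0$ and absorb the scaling into $A$. Then $\Phi=I+O_P(n^{-1/2})$. We use $K=2$ in CC and $K=1$ otherwise, and in MV we give $(f_1,\ldots,f_r)$ the uniform prior. The condition in part (iii) holds all the way up to the threshold:

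\begin{lemma}\label{lem:sub}
In each of the three models, suppose that $0\le\rho_1<\rho_c$. Then the distribution of $(V,W)$ is contiguous to its null distribution, and the condition in Theorem \ref{thm:general}(iii) holds.
\end{lemma}
The proof uses the conditioned second moment method, as developed for spiked matrices by \citet{mrz} and \citet{pwbm}.

\section{Minimax detection and estimation}
\subsection{The detection threshold}\label{sec:test}
Among all tests with size at most $\alpha$ on $\Theta_n(0)$, let $\beta_n(\alpha)$ be the supremum of the worst-case power over $\Theta_n(\rho)$. Let $\beta^I_n(\alpha)$ be the power of the Neyman--Pearson test based on $\lambda_1,\ldots,\lambda_p$. Clearly $\beta_n\ge\beta_n^I$.

\begin{theorem}\label{thm:test}
In each of SD, MV and CC, for any fixed rank $r$:
\begin{enumerate}
\item[(i)] If $\rho_1<\rho_c$, then $\beta_n(\alpha)-\beta_n^I(\alpha)\to0$ for each $\alpha\in(0,1)$. Moreover, $\beta_n(\alpha_n)\to0$ whenever $\alpha_n\to0$.
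\item[(ii)] If $\rho_1>\rho_c$, then a test that rejects for large $\lambda_1$ has size tending to zero and power tending to one.
\end{enumerate}
\end{theorem}
Part (ii) is the known half of the phase transition, and part (i) is new. If $a+b\ge1$ then $\rho_c\ge1$, so that no signal of fixed rank and strength can be detected consistently.

For rank one the limiting power is explicit. Suppose that $a<b$ and $a+b<1$, and put $\gamma_1=a/b$, $\gamma_2=a/(1-b)$ and $\theta=\rho^2/\{b(1-\rho^2)\}$. \citet{jo} show in all three models that, under the null hypothesis and locally uniformly below the threshold, the log likelihood ratio of the eigenvalues is asymptotically $N(-\sigma^2/2,\sigma^2)$, where
\[
\sigma^2=-\tfrac12\log(1-\delta^2),\qquad
\delta=\frac{\theta(\gamma_1+\gamma_2-\gamma_1\gamma_2)^{1/2}}{\gamma_1+\gamma_2+\theta\gamma_2}.
\]
In our parameterization $\delta=\rho^2/\rho_c^2$. Theorem \ref{thm:test} extends their power envelope to all tests.

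\begin{corollary}
If $r=1$, $a<b$, $a+b<1$ and $\rho<\rho_c$, then $\beta_n(\alpha)\to\Pr\{N(\sigma,1)>z_\alpha\}$, where $\sigma^2=-\frac12\log(1-\rho^4/\rho_c^4)$ and $z_\alpha$ is the upper $\alpha$ standard normal quantile.
\end{corollary}

\subsection{Canonical variables and weights}\label{sec:est}
Now let $r=1$ and $a+b<1$, and write $\kappa=\kappa_1$. In the notation of (\ref{eq:form}), the signal is described by three vectors, each determined up to sign:
\[
\text{the weights } w=A^{-T}e_1,\qquad\text{the variable } x=X^Tw=(U^0)^T,\qquad\text{the loadings } \ell=\Sigma w=Ae_1 .
\]
We measure the accuracy of estimates by the invariant criteria
\[
\mathcal A_{\rm var}=\cos^2(\hat x,x),\qquad \mathcal A_{\rm wt}=\cos^2(A^T\hat w,e_1),\qquad \mathcal A_{\rm load}=\cos^2(A^{-1}\hat\ell,e_1).
\]
The first is the criterion of \citet{bg}. In CC, the second is the squared correlation between the estimated and true canonical variables on a new unit. In SD it is the fraction of the optimal signal-to-noise ratio that the filter $\hat w$ attains. The standard estimators are $\hat x=v_1$, $\hat w=(XX^T)^{-1}Xv_1$ and $\hat\ell=Xv_1$.

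Let $\omega=b+(1-b)\rho^2$. Set $c=0$ if $\rho\le\rho_c$. If $\rho>\rho_c$, define $c\in(0,1)$ and $z_\rho$ by
\begin{equation}\label{eq:c}
c^2=\frac{\rho^4-\rho_c^4}{(\rho^2-\rho_c^4)\{a+(1-a)\rho^2\}},\qquad z_\rho=\frac{\omega\{a+(1-a)\rho^2\}}{\rho^2}.
\end{equation}

\begin{lemma}\label{lem:spec}
In each of the three models, $\cos^2(v_1,x)\to c^2$ and $\cos^2(v_2,x)\to0$ in probability. If $\rho>\rho_c$, then $\lambda_1\to z_\rho$ in probability, and $z_\rho$ exceeds the null limit of $\lambda_1$.
\end{lemma}
In CC, the limit of $\lambda_1$ is due to \citet{bhpz} and that of $\cos^2(v_1,x)$ to \citet{bg}. We include a short proof that covers $v_2$ and all three models. The next result shows that no estimator improves on these limits in the worst case.

\begin{theorem}\label{thm:est}
In each of SD, MV and CC, for every $\rho\in(0,1)$,
\[
\sup_{\hat x}\inf_{\Theta_n(\rho)}\E\mathcal A_{\rm var}\to c^2,\qquad
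\sup_{\hat w}\inf_{\Theta_n(\rho)}\E\mathcal A_{\rm wt}\to\frac{(1-a)c^2}{(1-a)c^2+\kappa(1-c^2)}.
\]
The suprema are over all estimators, which may depend on $\rho$. Both limits are attained by the standard estimators.
\end{theorem}

For example, if $a=0.2$, $b=0.3$ and $\rho^2=0.5$ in CC, the two minimax accuracies are about $0.61$ and $0.55$.

The lower bounds do not rely on ill-conditioned covariances. Under $\Pi$, $\Sigma$ has $p-r$ eigenvalues equal to one, and the others converge to $(1-a)/\kappa_j$. The same holds for the covariance of $Y$, with $b$ in place of $a$. Theorems \ref{thm:test} and \ref{thm:est} therefore remain true if these covariances are known to be rank-$r$ perturbations of the identity with condition numbers below a sufficiently large constant.

\subsection{A triangular equivariant estimator of the loadings}\label{sec:load}
One might now expect full invariance to cost nothing in any high-dimensional problem of fixed rank. This is not so, and the James--Stein effect survives for the loadings.

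Consider CC with $r=1$ and $\rho>\rho_c$. Write $X=LQ$, where $L$ is the lower triangular Cholesky factor of $XX^T$. Let $R=QP_WQ^T$, and let $v=Qv_1$ be its leading eigenvector, so that the standard estimator is $Lv$. Any estimator $Ld$ in which $d$ is a function of $R$ is equivariant under the lower triangular group.

When $\Sigma=I$, the denominator of its accuracy is $d^TL^TLd$. By (\ref{eq:mirror}), noise in the early coordinates of $d$ costs more than noise in the late ones, which suggests shifting weight to the late ones. On its own this helps for some loading vectors and hurts for others. A second term removes this dependence. Let
\[
\Delta=\diag(1/n,\ldots,p/n),\qquad \Delta_*=\Delta+\frac{c^2\Delta^2}{2(1-c^2)},\qquad \gamma=\frac{ab}{(1-a)\rho^2},\qquad P=I-vv^T,
\]
and define
\[
\hat\ell_\epsilon=L\left[v+\epsilon\left\{\Delta v-\gamma^{-1}P(R-bI)P\Delta_*v\right\}\right].
\]

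\begin{theorem}\label{thm:load}
In CC with $r=1$ and $\rho_c<\rho<1$, the standard estimator satisfies $\mathcal A_{\rm load}\to c^2/(1+ac^2)$ in probability. For every sufficiently small fixed $\epsilon>0$,
\[
\liminf_{n\to\infty}\inf_{\Theta_n(\rho)}\E\mathcal A_{\rm load}(\hat\ell_\epsilon)>\frac{c^2}{1+ac^2}.
\]
\end{theorem}
The proof shows that the derivative of $\log\mathcal A_{\rm load}(\hat\ell_\epsilon)$ at $\epsilon=0$ tends to $a^2/\{3(1+ac^2)\}$, uniformly over the parameter space.

\section{Discussion}\label{sec:disc}
This article has shown that the phase transition of canonical correlation analysis, MANOVA and generalized eigenvalue detection is a property of the statistical problems themselves. When the covariances are unknown, no test detects a signal of fixed rank consistently below it. For rank one, the envelope of \citet{jo} is the minimax power, and the angle of \citet{bg} is the minimax angle. The asymmetry of the mirror-Wishart distribution can be canceled for these purposes. It cannot be canceled for the loadings, where a triangular equivariant estimator gives a first-order gain.

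Several questions remain. We have not determined the minimax accuracy for the loadings, and we do not expect $\hat\ell_\epsilon$ to attain it. Theorem \ref{thm:test} does not cover the critical case $\rho_1=\rho_c$, and for $r>1$ it identifies the minimax power with the invariant envelope without evaluating it. Finally, Lemma \ref{lem:density} is exact in finite samples, so it may be useful for studying ranks that grow with $n$.

\appendix
\section{Proofs}
We use the following partition of a Wishart matrix \citep[Proposition 8.7]{eaton83}. Let $J$ be $p\times p$ with leading $r\times r$ block $J_{11}$. Then $J\sim\Wi_p(m,I)$ if and only if $J_{22}\sim\Wi_{p-r}(m,I)$, the columns of $J_{21}$ are i.i.d.\ $N(0,J_{22})$ given $J_{22}$, and the Schur complement $J_{11\bullet2}=((J^{-1})_{11})^{-1}$ is $\Wi_r(m-p+r,I)$ and independent of $(J_{21},J_{22})$. A \emph{frame} is a matrix with orthonormal rows. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$.

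\subsection{Proof of Lemma \ref{lem:density}}
\begin{proof}
Given $U$, the triples $(\Gamma_k,M_k,Z_k)$ are independent, so it is enough to treat one matrix. Let $G=Z\bar U^T$ and $Z_\perp=Z(I-\bar U^T\bar U)$. Given $U$ these are independent, $G$ is standard normal, and $V$ is the orthogonal sum of the row spaces of $\bar U$ and $Z_\perp$.

Choose a frame $Q_1$ for the row space of $Z_\perp$ as a measurable function of $(U,V)$, and write $Z_\perp=TQ_1$. In the polar decomposition of $Z_\perp$, the frame is uniform and independent of $Z_\perp Z_\perp^T$. Hence, given $(U,V)$, we have $T=(Z_\perp Z_\perp^T)^{1/2}O$ with $O$ an independent uniform orthogonal matrix, and $T^TT\sim\Wi_{p-r}(n-r,I)$. Now
\begin{equation}\label{eq:Lambda}
X=\Gamma\Lambda Q_0,\qquad \Lambda=\begin{pmatrix}M\Phi^{1/2}&0\\ G&T\end{pmatrix},\qquad Q_0=\begin{pmatrix}\bar U\\ Q_1\end{pmatrix}.
\end{equation}
The mirror product $J=\Lambda^T\Lambda$ has
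\[
J_{22}=T^TT,\qquad J_{21}=T^TG,\qquad J_{11\bullet2}=\Phi^{1/2}M^TM\Phi^{1/2}\sim\Wi_r(n-p,\Phi),
\]
and the last of these is independent of the first two. This is the partition of a $\Wi_p(n-r,I)$ matrix, except that $J_{11\bullet2}$ has scale $\Phi$ instead of $I$.

Since $\Gamma$ is uniform, $X$ is distributed as $\Gamma J^{1/2}Q_0$ given $J$. Its density with respect to $\nu_V$ is therefore the ratio of the $\Wi_r(n-p,\Phi)$ and $\Wi_r(n-p,I)$ densities at $J_{11\bullet2}$. Finally, $X^TX=Q_0^TJQ_0$ gives $J_{11\bullet2}=\Xi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
\begin{proof}
By Lemma \ref{lem:density}, $dP_n/d\tilde P_n=H=\prod_kh(X_k,U_k)$. This proves (i).

For one matrix write $N=n-p$. The Wishart moment generating function gives
\begin{equation}\label{eq:mom}
\int h^s\,d\nu_V=|\Phi|^{-sN/2}\,|I+s(\Phi^{-1}-I)|^{-N/2}=\exp\{O(N\|\Phi-I\|^2)\}
\end{equation}
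for fixed $s$ and $\Phi$ near $I$. Let $\mathcal G$ be the event that $\|\Phi_k-I\|\le B(n-p_k)^{-1/2}$ for all $k$. Then $\limsup P_n(\mathcal G^c)$ is arbitrarily small for large $B$, and $\tilde\E[H^21_{\mathcal G}]$ is bounded for fixed $B$. Part (ii) follows from the inequality $P_n(E)\le P_n(\mathcal G^c)+(\tilde\E[H^21_{\mathcal G}]\tilde P_n(E))^{1/2}$.

For (iii), we first consider deterministic sequences $U,U'$ with rows in $V$ that satisfy the bound defining $\mathcal G$ and have $\bar U\bar U'^T\to0$. We claim that
\begin{equation}\label{eq:chi}
\chi(U,U'):=\int h(X,U)h(X,U')\,d\nu_V\to1 .
\end{equation}
Let $F$ be a $2r\times n$ frame in $V$ whose row space contains the rows of $U$ and $U'$. Write $\bar U=SF$ and $\bar U'=S'F$. Under $\nu_V$, $J_F=(F(X^TX)^+F^T)^{-1}\sim\Wi_{2r}(N+r,I)$, and $\Xi=(SJ_F^{-1}S^T)^{-1}$.

Pass to a subsequence along which $S$, $S'$, $D=\sqrt N(I-\Phi^{-1})$ and $D'=\sqrt N(I-\Phi'^{-1})$ converge. By the central limit theorem, $(J_F-NI)/\sqrt N$ converges in distribution to a symmetric Gaussian matrix $G$ with an orthogonally invariant distribution and independent entries on and above the diagonal. By the delta method,
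\[
\big((\Xi-NI)/\sqrt N,\ (\Xi'-NI)/\sqrt N\big)\ \Rightarrow\ (SGS^T,\ S'GS'^T).
\]
The two limits are independent because $SS'^T\to0$. Since
\[
\log h=\tfrac12\tr[D(\Xi-NI)/\sqrt N]-\tfrac14\tr D^2+o(1),
\]
the two factors in (\ref{eq:chi}) converge jointly to independent limits. Each factor has mean one and, by (\ref{eq:mom}), a bounded fourth moment. This proves (\ref{eq:chi}).

Given $\mathbf V$, the density of the data under $P_n$ relative to $\tilde P_n$ is $\bar H$, the average of $H$ over the conditional distribution of $U$ given $\mathbf V$. Let $\bar H_B$ be the same average of $H1_{\mathcal G}$, and let $\pi=P_n(\mathcal G\mid\mathbf V)$. Then
\[
\tilde\E|\bar H-1|\le\tilde\E|\bar H_B-\pi|+2P_n(\mathcal G^c),\qquad
\tilde\E(\bar H_B-\pi)^2=\E\Big[1_{\mathcal G}(U)1_{\mathcal G}(U')\Big(\prod_k\chi(U_k,U_k')-1\Big)\Big].
\]
The last integrand is bounded by (\ref{eq:mom}), and tends to zero in probability by (\ref{eq:chi}). Letting $n\to\infty$ and then $B\to\infty$ completes the proof.
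\end{proof}

\subsection{Proof of Lemma \ref{lem:sub}}
\begin{proof}
We condition on $W$, whose distribution does not depend on $\rho$. In CC the claim about the signal rows of $Y$ follows by exchanging $X$ and $Y$, which leaves $\rho_c$ unchanged.

In each model, $\bar U$ has a density $F$ with respect to the uniform distribution on $r\times n$ frames, and $F$ is invariant under orthogonal maps that preserve $W$. By the law of large numbers,
\[
\Omega:=\bar UP_W\bar U^T\to\Omega_0=\diag(\omega_j),\qquad\omega_j=b+(1-b)\rho_j^2 .
\]
Given $\bar U$, the space $V$ is uniform among the $p$-dimensional subspaces that contain its rows. Under the null hypothesis $V$ is uniform and $\bar U$ is a uniform frame in $V$. So the likelihood ratio of $V$ is $\mathcal L=\E_0[F(\bar U)\mid V]$, and the conditional density of $\bar U$ among frames in $V$ is $F/\mathcal L$. Let $\mathcal G=\{\|\Omega-\Omega_0\|\le\varepsilon\}$, with $\varepsilon$ chosen below, and let $F_\varepsilon=F1_{\mathcal G}$.

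Under the null hypothesis, let $\bar U,\bar U'$ be independent uniform frames in $V$, and let $C=\bar U\bar U'^T$. Then $C$ is distributed as an $r\times r$ corner of a uniform $p\times p$ orthogonal matrix. Its density is $c_p|I-CC^T|^{(p-2r-1)/2}$ on $\|C\|<1$ \citep[Chapter 7]{eaton89}. As a function of a real index $t$, the normalizing constant $c_t$ is increasing, and $c_t\asymp t^{r^2/2}$ by Laplace's method.

The pair $(\bar U,\bar U')$ has an orthogonally invariant distribution, and its orbit is determined by $C$. Its density with respect to two independent uniform frames in $\mathbb R^n$ is therefore $(c_p/c_n)|I-CC^T|^{-(n-p)/2}$. For $\psi\ge0$ it follows that
\begin{equation}\label{eq:second}
\E_0[F_\varepsilon(\bar U)F_\varepsilon(\bar U')\psi(C)]\le\E_{F\otimes F}\big[1_{\mathcal G}1_{\mathcal G'}|I-CC^T|^{-(n-p)/2}\psi(C)\big].
\end{equation}
Under $F\otimes F$, splitting each frame along $W$ and $W^\perp$ gives
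\[
C=\mathcal T(C_1,C_2):=\Omega^{1/2}C_1\Omega'^{1/2}+(I-\Omega)^{1/2}C_2(I-\Omega')^{1/2}.
\]
Here $C_1$ and $C_2$ are corners of uniform orthogonal matrices of sizes $q$ and $n-q$, independent of each other and of $(\Omega,\Omega')$.

The linear map $\mathcal T$ satisfies two bounds for arbitrary arguments. First, $\|\mathcal T(C_1,C_2)\|\le\max_i\|C_i\|$, because $(\Omega^{1/2},(I-\Omega)^{1/2})$ is a frame. Second, if $\Omega=\Omega'=\Omega_0$, we apply the Cauchy--Schwarz inequality to each entry and use
\[
\frac{\omega_i\omega_j}{b}+\frac{(1-\omega_i)(1-\omega_j)}{1-b}=1+\frac{1-b}{b}\rho_i^2\rho_j^2<\frac1{1-a},
\]
which holds because $\rho_1<\rho_c$. By continuity there are $\varepsilon>0$ and $\tau<1$ such that, on $\mathcal G\cap\mathcal G'$ and for large $n$,
\begin{equation}\label{eq:frob}
(n-p)\|\mathcal T(C_1,C_2)\|_F^2\le\tau\{q\|C_1\|_F^2+(n-q)\|C_2\|_F^2\}.
\end{equation}

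We interpolate between these bounds. For $t\ge0$, use the singular value decomposition to write $C_i=C_i^-+C_i^+$, where the two parts have singular values $\min(\sigma_j(C_i),t)$ and $(\sigma_j(C_i)-t)_+$. The first bound gives $\sigma_j(C)\le t+\sigma_j(\mathcal T(C_1^+,C_2^+))$. Then (\ref{eq:frob}) gives
\[
(n-p)\sum_jf(\sigma_j(C))\le\tau\Big\{q\sum_jf(\sigma_j(C_1))+(n-q)\sum_jf(\sigma_j(C_2))\Big\}
\]
for $f(\sigma)=(\sigma-t)_+^2$. The inequality extends to $f(\sigma)=-\log(1-\sigma^2)$, because this function equals $\sigma^2+\frac12\int_0^1(\sigma-t)_+^2f'''(t)\,dt$ with $f'''\ge0$. Thus
\[
|I-CC^T|^{-(n-p)/2}\le|I-C_1C_1^T|^{-\tau q/2}\,|I-C_2C_2^T|^{-\tau(n-q)/2}.
\]
The right side has expectation $c_qc_{n-q}/(c_{(1-\tau)q}c_{(1-\tau)(n-q)})=O(1)$. After reweighting by it, $C_1$ and $C_2$ have corner densities with indices $(1-\tau)q$ and $(1-\tau)(n-q)$, so they still tend to zero in probability.

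Taking $\psi=1$ in (\ref{eq:second}) shows that $\E_0[F_\varepsilon\mid V]$ has a bounded second moment. As $\mathcal G$ has probability tending to one under $\rho$, contiguity follows.

Finally, let $\mathcal N_t=\E_0[F_\varepsilon(\bar U)F_\varepsilon(\bar U')1\{\|C\|>t\}\mid V]$ for $t>0$. Then $\mathcal N_t\le\mathcal L^2$, and $\E_0\mathcal N_t\to0$ by (\ref{eq:second}). For two conditionally independent draws under $\rho$ and any $\eta>0$,
\[
\Pr(\|C\|>t)\le2\Pr(\mathcal G^c)+\E_0[\mathcal N_t/\mathcal L]\le o(1)+\eta+\E_0[\mathcal N_t]/\eta .
\]
Hence $C\to0$ in probability.
\end{proof}

\subsection{Proof of Lemma \ref{lem:spec}}
Let $s=\{ab(1-a)(1-b)\}^{1/2}$ and $\lambda_\pm=a+b-2ab\pm2s$. We use two facts about the null case with $a+b<1$. The empirical distribution of the $\lambda_j$ converges in probability to the law with density $\{(\lambda_+-t)(t-\lambda_-)\}^{1/2}/\{2\pi at(1-t)\}$ on $[\lambda_-,\lambda_+]$ and mass $(1-b/a)_+$ at zero \citep{wachter}. Also, $\lambda_1\to\lambda_+$ in probability \citep{johnstone}.

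\begin{proof}
Let $\bar x=x/\|x\|$, $\omega_n=\bar x^TP_W\bar x$ and $m_n(z)=\sum_j(\bar x^Tv_j)^2/(\lambda_j-z)$ for nonreal $z$. Write $P_W\bar x=\omega_n\bar x+\{\omega_n(1-\omega_n)\}^{1/2}f$, with $f$ a unit vector orthogonal to $\bar x$. The compression of $P_W$ to $\bar x^\perp$ is $P'+(1-\omega_n)ff^T$, where $P'$ is a projection of rank $q-1$ with $P'f=0$.

The space $V'=V\cap\bar x^\perp$ is uniform in $\bar x^\perp$. Let $\phi$ be the projection of $f$ onto $V'$, and let $R'$ be the compression of $P'$ to $V'$. Then $\zeta_n=\phi^T(R'-z)^{-1}\phi$ has the same distribution for every $\rho$. The Schur complement and Sherman--Morrison formulas give
\begin{equation}\label{eq:schur}
\frac1{m_n(z)}+z=\frac{\omega_n}{1+(1-\omega_n)\zeta_n}.
\end{equation}

Put $k=a(1-b)/s$, and write $z=a+b-2ab+s(u+1/u)=(s/u)(1+ku)(1+u/k)$ with $|u|<1$. Define
\[
m_\rho(z)=\frac{-u(1+k\rho^2u)}{s(1+ku)(1-\rho_c^2u)(1-\rho^2u/\rho_c^2)} .
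\]
Stieltjes inversion shows that $m_0$ is the transform of the null limit law. Under the null hypothesis $\bar x$ is uniform on the unit sphere of $V$, so $m_n\to m_0$ and $\omega_n\to b$. Since $1/m_0+z=b(1+ku)$, (\ref{eq:schur}) yields $1+(1-b)\zeta_n\to1/(1+ku)$.

For general $\rho$ we have $1-\omega_n\to(1-b)(1-\rho^2)$, so (\ref{eq:schur}) yields $1/m_n+z\to\omega(1+ku)/(1+k\rho^2u)$. Using $s\rho_c^2=ab$ and $s/\rho_c^2=(1-a)(1-b)$, this rearranges to $m_n\to m_\rho$. Hence the measure with mass $(\bar x^Tv_j)^2$ at $\lambda_j$ converges weakly in probability to the measure with transform $m_\rho$.

Atoms of the limit correspond to poles in $|u|<1$, since a simple pole at $u=\pm1$ gives only an inverse square root singularity in $z$. The pole $u=-1/k$ corresponds to $z=0$, and $1/\rho_c^2>1$. So there is a nonzero atom only if $\rho>\rho_c$. It comes from $u_*=\rho_c^2/\rho^2$, lies at $z_\rho>\lambda_+$, and has mass
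\[
\frac{(1-u_*^2)(1+k\rho^2u_*)}{(1+ku_*)(1-\rho_c^2u_*)}=c^2 .
\]
The row space of $Z$ is a uniform subspace of codimension one in $V$, so $\lambda_2\to\lambda_+$ by interlacing. As the limit has no atom at $\lambda_+$, $(\bar x^Tv_2)^2\to0$. If $\rho>\rho_c$, the atom at $z_\rho$ can come only from $\lambda_1$, so $\lambda_1\to z_\rho$ and $(\bar x^Tv_1)^2\to c^2$. If $\rho\le\rho_c$, the limit has no atoms in $[\lambda_+/2,1]$, so $(\bar x^Tv_1)^2\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:test}}
\begin{proof}
For (i), apply Theorem \ref{thm:general}(iii) and Lemma \ref{lem:sub} both at $\rho$ and at $0$. Let $\varepsilon_n\to0$ bound the two total variation distances. Consider a test with size at most $\alpha$ and worst-case power $\beta$. Averaging over the priors, its rejection probability under $\tilde P_n$ is at most $\alpha+\varepsilon_n$ at $0$, and at least $\beta-\varepsilon_n$ at $\rho$.

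Under $\tilde P_n$ the data are generated from $(V,W)$ by the same randomization in both cases. The likelihood ratio of $(V,W)$ is invariant under orthogonal maps that preserve $W$, so it is a function of the eigenvalues. By the Neyman--Pearson lemma and the concavity of $\beta_n^I$,
\[
\beta\le\beta_n^I(\alpha+\varepsilon_n)+\varepsilon_n\le(1+\varepsilon_n/\alpha)\beta_n^I(\alpha)+\varepsilon_n .
\]
This proves the first claim. If $\alpha_n\to0$, then $\beta_n^I(\alpha_n+\varepsilon_n)\to0$ by the contiguity in Lemma \ref{lem:sub}, which proves the second.

For (ii), note that $\rho_c<\rho_1<1$ implies $a+b<1$. The first row of $U^0$ and the rows of $Z$ span a subspace of $V$ that follows the rank-one model with strength $\rho_1$. By Lemma \ref{lem:spec}, $\lambda_1\ge z_{\rho_1}-o_P(1)$. Under the null hypothesis $\lambda_1\to\lambda_+<z_{\rho_1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:est}}
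\begin{proof}
We first evaluate the standard estimators, whose accuracies have the same distribution throughout $\Theta_n(\rho)$. The limit for $\hat x$ is given by Lemma \ref{lem:spec}. As in (\ref{eq:Lambda}), $A^{-1}X=\Lambda Q_0$, where the leading entry of $\Lambda$ is now $\|x\|$. Hence $A^T\hat w=\Lambda^{-T}Q_0v_1$.

Write $Q_0v_1=(c_n,(1-c_n^2)^{1/2}\xi^T)^T$, where $c_n^2\to c^2$ and the unit vector $\xi$ is independent of $(G,T)$. The last $p-1$ coordinates of $A^T\hat w$ form the vector $t=(1-c_n^2)^{1/2}T^{-T}\xi$. The first coordinate is $(c_n-G^Tt)/\|x\|$. We have $\|T^{-T}\xi\|^{-2}\sim\chi^2_{n-p+1}$, $G^Tt=O_P(n^{-1/2})$ and $\|x\|^2/n\to\kappa$. These give the stated limit for $\mathcal A_{\rm wt}$.

To bound an arbitrary estimator we work first under $\tilde P_n$. Given $(V,W)$ and the data, $\bar x$ has a density on the unit sphere of $V$ proportional to $F(\bar x^TP_W\bar x)$, as in the proof of Lemma \ref{lem:sub}. Up to constants, $F(t)$ equals
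\[
\{1-\theta_1t/(1+\theta_1)\}^{-n/2},\qquad {}_1F_1(n/2;q/2;\delta_1t/2),\qquad {}_2F_1(n/2,n/2;q/2;\rho^2t)
\]
in SD, MV and CC respectively. These are the likelihood ratios of a scaled variance ratio, a noncentral beta variable and a squared multiple correlation \citep{muirhead}. All three are increasing.

By symmetry under sign changes, the conditional second moment matrix of $\bar x$ is diagonal in the basis $v_1,\ldots,v_p$. Exchanging two coordinates and using the monotonicity of $F$ shows that its entries satisfy $\mu_1\ge\mu_2\ge\cdots$. By Lemma \ref{lem:spec}, $\E\mu_2=\E\cos^2(v_2,x)\to0$. Let $y=\bar x-(\bar x^Tv_1)v_1$. For any vector $t$ computed from the data, the conditional expectation of $(t^Ty)^2$ is at most $\mu_2\|t\|^2$. Therefore
\begin{equation}\label{eq:resid}
t^Ty=o_P(\|t\|).
\end{equation}
Taking $t=\hat x$ gives $\cos^2(\hat x,x)\le c^2+o_P(1)$.

For the weights, let $B=(XX^T)^{-1}X$, so that $B^TB=(X^TX)^+$. Under $\tilde P_n$, both $\|B\bar x\|^{-2}$ and $\|Bv_1\|^{-2}$ are $\chi^2_{n-p}$. Also $\|B\|^2=O_P(1/n)$, because the smallest eigenvalue of a $\Wi_p(n-1,I)$ matrix is of order $n$ when $a<1$. Taking $t=B^T\hat w$ in (\ref{eq:resid}) gives
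\[
\tau_n:=\cos^2(\hat w,B\bar x)\le c^2+o_P(1).
\]
By Theorem \ref{thm:general}(ii), both bounds also hold under $P_n$.

Under $P_n$, the matrix $A$ of (\ref{eq:form}) is $\Gamma\diag(\sigma_n,I)$, where $\sigma_n^2=M^2/(n\kappa)\to(1-a)/\kappa$. Since $Bx=w$ is proportional to $\Gamma e_1$,
\[
\mathcal A_{\rm wt}=\frac{\sigma_n^2\tau_n}{\sigma_n^2\tau_n+1-\tau_n}\le\frac{(1-a)c^2}{(1-a)c^2+\kappa(1-c^2)}+o_P(1).
\]
The accuracies are bounded, and an infimum over $\Theta_n(\rho)$ is at most the prior average. This proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:load}}
\begin{proof}
By triangular equivariance we may take $A$ to be orthogonal, so that $\ell$ is a unit vector. All remainders below are uniform in $\ell$. The matrix $X$ is then standard normal, $L$ and $Q$ are independent, and $L$ has Bartlett's distribution. Let $J=L^TL$, $g=L^T\ell=Qx$ and $\bar g=g/\|g\|$. The accuracy of $Ld$ is $(g^Td)^2/d^TJd$. The derivative of its logarithm at $v$ in the direction $d$ is $2D(d)$, where
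\[
D(d)=\frac{\bar g^Td}{\bar g^Tv}-\frac{v^TJd}{v^TJv}.
\]

\emph{Mirror-Wishart moments.} The columns $L_j$ of $L$ are independent. Their second moment matrices are $B_j=\diag(0,\ldots,0,n-j+1,1,\ldots,1)$, with $n-j+1$ in position $j$. Note that $\sum_jB_j=nI$ and $\tr B_j=n+p+1-2j$. For a polynomial $\varphi$, with $\varphi_j=\varphi(j/n)$,
\begin{align*}
\E[g^T\varphi(\Delta)g]&=\sum_j\varphi_j\,\ell^TB_j\ell,\\
\E[g^TJ\varphi(\Delta)g]&=\sum_j\varphi_j\left\{\E[\|L_j\|^2g_j^2]+\ell^T(nI-B_j)B_j\ell\right\}.
\end{align*}
The matrix $L$ is a 1-Lipschitz function of a standard normal vector, and $\E\|L\|^6=O(n^3)$. The Gaussian Poincar\'e inequality therefore shows that these two quadratic forms have variances $O(n)$ and $O(n^3)$. It also gives $\mathrm{Var}(g_j^2)\le4\,\ell^TB_j\ell$, while $\mathrm{Var}\|L_j\|^2=O(n)$. Hence replacing $\E[\|L_j\|^2g_j^2]$ by $(\tr B_j)\ell^TB_j\ell$ changes the second sum by $O(n^{3/2})$.

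With $s_i=i/n$, and using $\|g\|^2/n\to1$, we obtain
\begin{align*}
\bar g^T\varphi(\Delta)\bar g&=\sum_i\ell_i^2\Big\{(1-s_i)\varphi(s_i)+\int_0^{s_i}\varphi(t)\,dt\Big\}+o_P(1),\\
n^{-1}\bar g^TJ\varphi(\Delta)\bar g&=\sum_i\ell_i^2\Big\{(1-s_i)(1+a-s_i)\varphi(s_i)+\int_0^{s_i}(2+a-2t)\varphi(t)\,dt\Big\}+o_P(1).
\end{align*}
For $\varphi=1$ the second expression in braces equals $1+a$. For $\varphi(t)=t$ it equals $(1+a)s_i-(2+a)s_i^2/2+s_i^3/3$, which is also the first expression for $\varphi(t)=(1+a)t-t^2/2$. Hence
\begin{equation}\label{eq:m1}
n^{-1}\bar g^TJ\bar g\to1+a,\qquad n^{-1}\bar g^TJ\Delta\bar g=\bar g^T\{(1+a)\Delta-\Delta^2/2\}\bar g+o_P(1).
\end{equation}
The diagonal entries of $J$ are independent chi-squared variables with the means in (\ref{eq:mirror}), so
\begin{equation}\label{eq:m2}
\tr(J)/(np)\to1,\qquad\tr(J\Delta)/(np)\to a/2-a^2/6 .
\end{equation}

\emph{The first correction.} The conditional distribution of $Y$ depends on $X$ only through $x=Q^Tg$. So given $L$, the distribution of $R$ is invariant under conjugation by orthogonal matrices that fix $g$. Choose the sign of $v$ so that $c_n=v^T\bar g\ge0$, and write $v=c_n\bar g+(1-c_n^2)^{1/2}\xi$. Then $c_n\to c$ by Lemma \ref{lem:spec}, and given $L$, $\xi$ is a uniform unit vector orthogonal to $\bar g$.

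Thus, for any matrix $N$ that is a function of $L$ and has $\|N\|=O_P(1)$, we have $\xi^TN\xi=\tr(N)/p+o_P(1)$ and $\bar g^TN\xi=o_P(1)$. By (\ref{eq:m1}) and (\ref{eq:m2}), $v^TJv/n\to1+ac^2$. This proves the claim about the standard estimator. The same formulas give
\begin{equation}\label{eq:D1}
D(\Delta v)=\frac{1-c^2}{1+ac^2}\left\{\bar g^T\Delta_*\bar g-\frac a2+\frac{a^2}6\right\}+o_P(1).
\end{equation}

\emph{The second correction.} Let $y=(1-c_n^2)^{1/2}\bar g-c_n\xi$, so that $y\perp v$ and $\bar g=c_nv+(1-c_n^2)^{1/2}y$. Since $\bar g^TR\bar g\to\omega$ and $\lambda_1\to z_\rho$, (\ref{eq:c}) gives
\[
y^TRy\to\frac{\omega-c^2z_\rho}{1-c^2}=b+\gamma .
\]
Given $(L,v,y)$, the distribution of $R$ is invariant under conjugation by orthogonal matrices that fix $v$ and $y$. Also $\|R\|\le1$ and $\tr(R)/p\to b$. Let $t_1,t_2$ be functions of $(L,v,y)$ with norms $O_P(1)$. Splitting $Pt_1$ and $Pt_2$ into components along $y$ and orthogonal to $y$, we get
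\[
t_1^TP(R-bI)Pt_2=\gamma\,(t_1^Ty)(y^Tt_2)+o_P(1).
\]
Apply this with $t_2=\Delta_*v$ and with $t_1=\bar g$ and $t_1=Jv/n$. The result is
\[
D\big(\gamma^{-1}P(R-bI)P\Delta_*v\big)=D(y)\,y^T\Delta_*v+o_P(1).
\]
By (\ref{eq:m1}) and (\ref{eq:m2}), $v^TJy/n\to ac(1-c^2)^{1/2}$, so $D(y)\to(1-c^2)^{1/2}/\{c(1+ac^2)\}$. Further,
\[
y^T\Delta_*v=c(1-c^2)^{1/2}\{\bar g^T\Delta_*\bar g-\tr(\Delta_*)/p\}+o_P(1),\qquad
\frac{\tr\Delta_*}{p}\to\frac a2+\frac{a^2c^2}{6(1-c^2)}.
\]

\emph{Conclusion.} When the second correction is subtracted from (\ref{eq:D1}), the terms in $\bar g^T\Delta_*\bar g$ cancel. This leaves
\[
D\big(\Delta v-\gamma^{-1}P(R-bI)P\Delta_*v\big)\to\frac{a^2}{6(1+ac^2)}>0 .
\]
The norm of this direction is bounded by a constant. With probability tending to one, $c_n\ge c/2$ and the eigenvalues of $J/n$ lie in a fixed compact subset of $(0,\infty)$. On this event, the second derivative of $\log\mathcal A_{\rm load}(\hat\ell_\epsilon)$ is bounded by a constant on a fixed neighborhood of $\epsilon=0$. By Taylor's theorem, for each sufficiently small $\epsilon>0$,
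\[
\log\mathcal A_{\rm load}(\hat\ell_\epsilon)\ge\log\frac{c^2}{1+ac^2}+\frac{\epsilon a^2}{6(1+ac^2)}
\]
with probability tending to one, uniformly in $\ell$. Taking expectations completes the proof.
\end{proof}

\end{document}
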